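\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\End}{\mathrm{End}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\Tay}{\mathrm{Tay}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frq}{\mathfrak{q}}

\begin{document}

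\title[Uniformity in the Tate-Voloch conjecture]{On lower ramification subgroups and uniformity in the Tate-Voloch conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a complete algebraically closed extension of $\bQ_p$ and $X$ be a closed subscheme of an abelian scheme $A$ over $\cO_C$. We prove that the points of a finite rank subgroup of $A(C)$ which are $p$-adically close to $X$ lie, modulo a prescribed power of $p$, in boundedly many cosets contained in $X$. The required closeness and the number of cosets depend only on $p$, that power, the rank and the degrees. The proof compares lower ramification subgroups of different depths through the Frobenius map of the tilt of $C$. As applications, we bound uniformly the number of torsion points near $X$ when its special fiber contains no coset of positive dimension, and we obtain the Tate-Voloch conjecture for abelian varieties over $C$ with good reduction.
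\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$. Let $C$ be a complete algebraically closed extension of $\bQ_p$, with valuation $v$ normalized by $v(p)=1$ and valuation ring $\cO_C$. Put $\cO_{C,m}=\cO_C/p^m\cO_C$. Let $A$ be an abelian scheme over $\cO_C$ and $X$ be a closed subscheme. We say that $P\in A(\cO_C)=A(C)$ \emph{lies on $X$ modulo $p^m$} if its reduction belongs to $X(\cO_{C,m})$. We say that $(A,X)$ has \emph{degree at most $D$} if $A$ admits a closed immersion into $\bP^D_{\cO_C}$ of degree at most $D$ under which $X$ is cut out in $A$ by finitely many forms of degree at most $D$. The rank of an abelian group $\Gamma$ is $\dim_\bQ(\Gamma\otimes\bQ)$.

The torsion points close to the origin of $A$ are recorded by the lower ramification subgroups of the group schemes $A[p^n]$. Over a discretely valued base, Hattori (\cite{Ha}) computed these subgroups from Breuil-Kisin modules, in terms of ideals of the Witt ring of the tilt. They vanish beyond the index $1/(p-1)$, whatever $A$ and its field of definition are.

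Tate and Voloch (\cite{TV}) conjectured that the origin can be replaced by any subvariety: in a semi-abelian variety over $\mathbb{C}_p$, the torsion points outside a closed subvariety are bounded away from it. They proved this for tori, and Scanlon (\cite{Sc1}, \cite{Sc2}) proved it for semi-abelian varieties defined over a finite extension of $\bQ_p$; see also \cite{Cor}. Scanlon's argument uses the Galois group of that extension, and the resulting bound depends on it.

In this paper, we prove a theorem of this kind which is uniform over all abelian schemes and all subschemes of bounded degree. It holds for subgroups of finite rank, and there is no condition on $p$, on the dimension of $X$, on the Newton polygon or on the ramification.

\begin{thm}\label{main}
Let $D,m\geq 1$ and $r\geq 0$ be integers. There exists an integer $N=N(p,D,r,m)$ with the following property. For any $C$, any pair $(A,X)$ of degree at most $D$ over $\cO_C$ and any subgroup $\Gamma\subseteq A(C)$ of rank at most $r$, there are at most $N$ pairs
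\[
(Q_l,\alpha_l)\in A(\cO_{C,m})\times \End(A\otimes\cO_{C,m})
\]
satisfying the following.
\begin{enumerate}
\item The morphism $x\mapsto Q_l+\alpha_l(x)$ of $A\otimes\cO_{C,m}$ factors through $X\otimes\cO_{C,m}$.
\item If $P\in\Gamma$ lies on $X$ modulo $p^N$, then its reduction modulo $p^m$ belongs to $Q_l+\alpha_l(A(\cO_{C,m}))$ for some $l$.
\end{enumerate}
\end{thm}

It is necessary to allow cosets which exist only modulo $p^m$. Indeed, take non-isogenous elliptic curves $E,E'$ over $\cO_C$ whose Weierstrass equations agree modulo $p^n$, and let $X$ be the intersection of $E\times E'$ with the diagonal of $\bP^2\times\bP^2$. Then $X(C)$ is finite, while infinitely many torsion points lie on $X$ modulo $p^n$. When no coset is present, we obtain a bound on the number of points.

\begin{thm}\label{count}
There exists an integer $N=N(p,D)$ with the following property. Let $(A,X)$ be a pair of degree at most $D$ over any $\cO_C$. Suppose that the special fiber of $X$ contains no translate of a non-zero abelian subvariety. Then at most $N$ torsion points of $A(C)$ lie on $X$ modulo $p^N$.
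\end{thm}

For points lying exactly on $X$, finiteness is due to Raynaud (\cite{Ra}), and uniform bounds for all abelian varieties in characteristic zero were proved by Dimitrov-Gao-Habegger, K\"uhne and Gao-Ge-K\"uhne (\cite{DGH}, \cite{Ku}, \cite{GGK}). Their proofs use heights, and do not apply to points which are merely close to $X$ at one place. The $p$-adic bounds of Coleman and Buium for curves (\cite{Col}, \cite{Bu}; see \cite{DP} for positive rank) are explicit, but restrict the ramification of the base field. Theorem \ref{count} gives in particular a local proof of a uniform Manin-Mumford bound with no such restriction. The same method removes the algebraicity hypothesis from Scanlon's theorem in the case of good reduction.

\begin{thm}\label{TV}
Let $A$ be an abelian scheme over $\cO_C$ and $X$ be a finitely presented closed subscheme. There exists an integer $N$ such that every torsion point lying on $X$ modulo $p^N$ lies on $X$.
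\end{thm}

Our constants are not effective, and we do not treat bad reduction. For $r>0$, Theorem \ref{main} is a statement modulo $p^m$ and does not reprove the theorem of Faltings.

In place of a Galois action we use the Frobenius map of the tilt. Tilting was brought into this circle of problems by Xie (\cite{Xi}) and Qiu (\cite{Qi}). We take an ultraproduct of putative counterexamples. Then the abelian scheme is approximated, at successive depths, by a finite chain of abelian schemes of characteristic $p$. On each of them we show that the subquotients of the lower ramification filtration of a group of bounded rank are Frobenius twists of a bounded amount of data (Proposition \ref{depth}). It follows that any limit of points of the group is, up to a multiple, a finite sum of Frobenius twists plus a generic point of an abelian subvariety (Theorem \ref{structure}). This is an approximate analogue of the $F$-sets of Moosa and Scanlon (\cite{MS}). Finally, the Zariski closure of the untilt of such a point is a coset (Proposition \ref{lift}). The results of Section \ref{stab} in characteristic $p$ are relatives of Hrushovski's theorem (\cite{Hr}), and their use of jets goes back to Abramovich-Voloch (\cite{AV}) and Pillay-Ziegler (\cite{PZ}). We prove them directly.

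\section{Subvarieties with finite stabilizer}\label{stab}

In this section, we prove two rigidity statements on Zariski closures of analytically defined points. The \emph{locus} of a point over an algebraically closed field $K$ is the smallest closed $K$-subvariety containing it. Stabilizers and kernels are given their reduced structure unless otherwise stated. A \emph{coset} is a translate of an abelian subvariety, and a \emph{multiple} is a multiple by a positive integer. The valuation of a tuple is the minimum of the valuations of its entries. We write $\hat{A}$ for the formal group of $A$.

We use the following standard facts freely. Homomorphisms and abelian subvarieties of abelian varieties do not change under extensions of algebraically closed fields (\cite{Con}). Homomorphisms of abelian schemes over a valuation ring extend from the generic fiber (\cite[I, Proposition 2.7]{FC}), and over a local ring they are determined by their special fiber (\cite[Corollary 6.2]{MFK}).

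For an abelian subvariety $B$ of $A$, there exist $\alpha,\beta\in\End(A)$ such that $\alpha+\beta$ is a positive integer and $\beta(A)=B=\Ker(\alpha)^0$. We call them \emph{projectors} for $B$. The group $\alpha(A)\cap B$ is finite. If $B$ is the identity component of the stabilizer of an irreducible subvariety $Z$, then $\alpha(Z)$ has finite stabilizer.

Let $k\subseteq K$ be algebraically closed fields and $A$ be an abelian variety over $K$. We let $A^k$ denote its largest abelian subvariety isogenous to one defined over $k$. There exist an abelian variety $T$ over $k$, an integer $n>0$ and homomorphisms
\begin{equation}\label{trace}
h:T_K\to A,\quad h':A\to T_K\quad\text{with}\quad h(T_K)=A^k,\quad h'h=n.
\end{equation}
Note that $hh'=n$ on $A^k$.

\begin{lem}\label{descent}
Let $k\subseteq K_1,K_2\subseteq\Omega$ be algebraically closed fields such that $K_1$ and $K_2$ are linearly disjoint over $k$. Let $A$ be an abelian variety over $K_1$ and $Z$ be the locus of $P\in A(\Omega)$ over $K_1$. Then $Z$ lies in a translate of $A^k$ in each of the following cases.
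\begin{enumerate}
\item $Z$ has finite stabilizer and $Z_\Omega-P$ is defined over $K_1K_2$.
\item There are an elliptic curve $E$ over $k$ and $\theta\in E^n(K_2)$ with the following two properties. The locus $W$ of $P$ over $\overline{K_1(\theta)}$ has finite stabilizer. For $\alpha\in\End(A\times E^n)$, the locus of $\alpha(P,\theta)$ over $K_1$ lies in a translate of $A^k\times E^n$ whenever it has finite stabilizer.
\end{enumerate}
\end{lem}
\begin{proof}
In the case (1), any automorphism of $\Omega$ over the perfect field $K_1K_2$ moves $P$ by an element of the stabilizer. Thus a multiple of $P$ is rational over $K_1K_2$. It defines a rational map $U_{K_1}\dashrightarrow A$ for some variety $U$ over $k$. This map factors through the Albanese variety of $U$, and the assertion follows.

In the case (2), let $Z^+$ be the locus of $(P,\theta)$ over $K_1$ and $B$ be the identity component of its stabilizer. Since $W$ is a component of the fiber of $Z^+$ over $\theta$, it is stable under $(B\cap A)^0$. Hence $B\to E^n$ has finite kernel, and $B$ is isogenous to an abelian variety over $k$. Applying the assumption to the projector $\alpha$ for $B$, we see that $Z^+$ lies in a translate of $\alpha^{-1}(A^k\times E^n)^0=A^k\times E^n$.
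\end{proof}

Let $K$ be an algebraically closed field of characteristic $p$, and $F$ be a separable algebraic extension of $K(y)$ or $\Frac(K[[y]])$, where $y=(y_1,\ldots,y_d)$. The substitution $y\mapsto y+\varepsilon$ extends to the Taylor map $\Tay:F\to F[[\varepsilon]]$. Its field of constants is $\cap_n F^{p^n}=K$. By the Wronskian criterion for Hasse derivatives, the map
\begin{equation}\label{wronski}
F'\otimes_K F\to F'[[\varepsilon]],\quad a\otimes f\mapsto a\,\Tay(f)
\end{equation}
is injective for any extension $F'/F$.

In the rest of this section, $M\subseteq\Omega$ are algebraically closed fields, complete for a non-trivial valuation of height one, with residue fields $k_M\subseteq k_\Omega$ of characteristic $p$. We fix a non-zero $\varpi\in\frm_M$ dividing $p$, algebraically closed fields $\kappa\subseteq K$ and compatible homomorphisms $\kappa\to\cO_M/\varpi$ and $K\to\cO_\Omega/\varpi$. We assume that
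\begin{equation}\label{disj}
\text{$K$ and $k_M$ are linearly disjoint over $\kappa$ in $k_\Omega$.}
\end{equation}
Then $K$ lifts uniquely to a trivially valued subfield of the tilt $\Omega^\flat$, which is $\Omega$ itself in characteristic $p$. The Teichm\"uller lifts of a $\kappa$-basis of $K$ are orthonormal over $M$.

\begin{prop}\label{formal}
Suppose that $\Omega$ has characteristic $p$. Let $A$ be an abelian variety over $K$, $H$ be a commutative formal Lie group over $\kappa$ and $\phi:H_K\to\hat{A}$ be a homomorphism. Let $u\in H(\frm_M)$ and $P=\phi(u)$. If the locus of $P$ over $\overline{KM}$ has finite stabilizer, then $P\in A^\kappa(\Omega)$.
\end{prop}
\begin{proof}
Let $Z$ be the locus of $P$ over $K$. It contains the reduction $0$ of $P$, so it suffices to show that $Z$ lies in a translate of $A^\kappa$. The locus over $\overline{KM}$ is defined over $\overline{K(\theta)}$ for some $\theta\in\hat{E}^n(\frm_M)$, where $E$ is an elliptic curve over $\kappa$. Each $\alpha(P,\theta)$ is a point of the same kind as $P$, for the formal group $H\times\hat{E}^n$. By Lemma \ref{descent} (2), we may thus assume that $Z$ has finite stabilizer.

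Let $x$ be coordinates on $H$. Let $\cO\subseteq M$ and $\cO_K\subseteq\Omega$ be the images of $\kappa[[x]]$ and $K[[x]]$ under the evaluation at $u$. By orthonormality, the second kernel is generated by the first. Choose a power series subring $\kappa[[y]]$ over which $\cO$ is finite and generically etale (\cite[Th\'eor\`eme 7.1]{GO}). Then $\cO_K=\cO\otimes_{\kappa[[y]]}K[[y]]$, and we have a Taylor map on $\Frac(\cO_K)$ which sends $\cO$ into $M[[\varepsilon]]$. By (\ref{wronski}), the locus of $\Tay(P)$ over $\Omega$ is $Z_\Omega$. Hence $Z_\Omega-P$ is the locus of
\[
\Tay(P)-P=\phi(\Tay(u)-u).
\]
The difference $\Tay(u)-u$, taken in $H$, has coordinates in $M[[\varepsilon]]$ without constant term. Therefore the right-hand side has coefficients in $KM$, and Lemma \ref{descent} (1) applies.
\end{proof}

For an abelian scheme $A$, put $\tilde{A}(-)=\varprojlim_{[p]}A(-)$. If $A$ is defined over $\cO_\Omega$, then $\tilde{A}(\cO_\Omega)\to\tilde{A}(\cO_\Omega/\varpi)$ is bijective (compare \cite[Proposition 3.1.3]{SW}). We obtain a homomorphism
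\[
\tau:\tilde{A}(\cO_\Omega/\varpi)\to A(\cO_\Omega),\quad (x_n)_{n\geq 0}\mapsto\lim_n p^n\hat{x}_n,
\]
where $\hat{x}_n$ is any lift of $x_n$. It is functorial in $A$.

\begin{prop}\label{lift}
Let $A'$ be an abelian variety over $\kappa$ and $A$ be a projective abelian scheme over $\cO_M$ lifting $A'\otimes\cO_M/\varpi$. Let $x=(x_n)\in\tilde{A}'(K)$ and $P=\tau(x)$.
\begin{enumerate}
\item If $\Omega$ has characteristic zero, then the locus of $P$ over $M$ is a coset.
\item Suppose that $\Omega$ has characteristic $p$, and that the locus of $P$ over $\overline{K'M}$ has finite stabilizer for some algebraically closed field $K'$ with $\kappa\subseteq K'\subseteq K$. Then $nP-f(x_0)\in A(M)$ for some $n>0$ and some homomorphism $f:A'_M\to A_M$.
\end{enumerate}
\end{prop}

Let $Z$ be the locus of $P$ over $M$, $Y$ be the locus of $x_0$ over $\kappa$ and $A''$ be the abelian subvariety generated by $Y-Y$. The group $\hat{A}'(\frm_{\Omega^\flat})$ is uniquely $p$-divisible, and so $\tau$ induces a homomorphism $\hat{A}'(\frm_{\Omega^\flat})\to\hat{A}(\frm_\Omega)$. We deduce the proposition from the following estimate.

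\begin{lem}\label{holder}
If $Z$ has finite stabilizer, then there exists $c>0$ satisfying $v(\tau(y))\geq c\,v(y)$ for any $y\in\hat{A}''(\frm_{\Omega^\flat})$.
\end{lem}
\begin{proof}
We may assume that $d=\dim Y$ is positive and $K=\overline{\kappa(Y)}$. Let $\cK\subseteq\cO_\Omega$ be the closed $\cO_M$-span of the Teichm\"uller lifts of $K$. It is a ring with $\cK/\varpi=K\otimes_\kappa\cO_M/\varpi$, and $P\in A(\cK)$.

First we move $P$ inside $Z$. A separating transcendence basis of $\kappa(Y)$ gives a Taylor map. It extends to $K$ if we allow exponents $q\in\bZ[1/p]_{\geq 0}^d$. Put
\[
y(\varepsilon)=\Tay(x_0)-x_0\in\hat{A}'(\kappa(Y)[[\varepsilon]]).
\]
We use coordinates on $\hat{A}'$ which are rational functions. The coordinates of $y(\varepsilon)$ are obtained by solving polynomial equations with invertible Jacobian. Thus the coefficient of $\varepsilon^q$ is a polynomial of degree $O(|q|)$ in finitely many fixed elements of $\kappa(Y)$. On a normal projective model of $Y$, we can therefore choose an effective divisor $\mathcal{D}$ such that this coefficient lies in $K_{|q|}$, where
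\[
K_\eta=\{f\in\kappa(Y)^{1/p^\infty}\mid f=0\text{ or }\mathrm{div}(f)+\eta \mathcal{D}\geq 0\}.
\]
Let $\cK_\eta\subseteq\cK$ be the closed $\cO_M$-span of the Teichm\"uller lifts of $K_\eta$. Since the Witt addition polynomials are homogeneous, the lifts of a $\kappa$-basis of $K_\eta$ form an orthonormal basis of $\cK_\eta$. We also have $\cK_\eta\cK_{\eta'}\subseteq\cK_{\eta+\eta'}$.

Consider the ring of series $\sum_q d_q\varepsilon^q$ with $d_q\in\cK$ and $v(d_q)+|q|\to\infty$, and its closed subring $\cR$ defined by $d_q\in\cK_{|q|}$. The Taylor map of the perfect field $K$ lifts to an $\cO_M$-algebra homomorphism from $\cK$ to the former ring, and
\begin{equation}\label{move}
\Tay(P)=P+\delta(\varepsilon),\qquad \delta(\varepsilon)=\tau(y(\varepsilon)).
\end{equation}
The coordinates of $p^{-n}y(\varepsilon)$ are $p$-power roots of power series in those of $y(\varepsilon)$, so they lift to $\cR$. By the limit formula for $\tau$, the coordinates of $\delta(\varepsilon)$ lie in $\cR$ and have no constant term. For a $d$-tuple $a$ in $\frm_{\Omega^\flat}$, the substitution $\varepsilon^q\mapsto(a^q)^\sharp$ gives $\delta(a)=\tau(y(a))$. Since $Z$ is defined over $M$, the equality (\ref{move}) shows $P+\delta(a)\in Z$.

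Next we use the stabilizer. Let $\cN$ be a symmetric very ample line bundle on $A$ such that $Z$ is cut out by sections $s$ of $\cN$. Let $f_1,\ldots,f_b$ be a basis of the image of $H^0(A_M,\cN^2)$ in $H^0(Z,\cN^2)$. For any such $s$ and any section $s'$ of $\cN$, the theorem of the square gives sections $g_l$ of $\cN^2$ satisfying
\[
s(z+w)s'(z-w)=\sum_l f_l(z)g_l(w)\quad\text{on }Z\times A_M.
\]
Let $s$ and $s'$ run over bases. The common zeros of the resulting $g_l$ form the stabilizer of $Z$. After scaling $s$, we regard the $g_l$ as power series on $\hat{A}$ over $\cO_M$. By the Nullstellensatz, there is a constant $c_1$ such that
\begin{equation}\label{loj}
\min_{s,s',l}v(g_l(w))\leq c_1v(w)
\end{equation}
for any $w\in\hat{A}(\frm_\Omega)$ sufficiently close to zero.

Embedding the invertible module $P^*\cN^2[1/\varpi]$ in $\cK[1/\varpi]$, we regard the $f_l(P)$ as $M$-linearly independent elements of $\cK[1/\varpi]$. Take a smooth point of the model outside $\mathcal{D}$ and a monomial valuation at it with positive $\bQ$-linearly independent weights. Extend it to a valuation $\nu$ of $K$, whose residue field is $\kappa$, and then to $K\otimes_\kappa k_M$, trivially on $k_M$. By Gaussian elimination, we may suppose that the basis $f_l$ was chosen so that $f_l(P)\in\cK$ and their reductions are non-zero with distinct values under $\nu$. By B\'ezout's theorem, non-zero elements of $K_\eta\otimes k_M$ satisfy $0\leq\nu\leq c_2\eta$ for a constant $c_2$. Hence for a sufficiently small $\eta>0$ no cancellation occurs in the reduction, and
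\begin{equation}\label{orth}
v\Big(\sum_l f_l(P)\gamma_l\Big)=\min_l v(\gamma_l)\quad\text{for any }\gamma_l\in\cK_\eta.
\end{equation}

Now let $a$ have entries in $\frm_{M^\flat}$. Since $g_l(\delta(\varepsilon))\in\cR$, the element $g_l(\delta(a))$ differs from an element of $\cK_\eta$ by one of valuation at least $\eta v(a)$. We also have $\sum_l f_l(P)g_l(\delta(a))=0$. Thus (\ref{orth}) gives $v(g_l(\delta(a)))\geq\eta v(a)$. By (\ref{loj}), we obtain $v(\delta(a))\geq c_3v(a)$ with $c_3=\eta/c_1$ when $v(a)$ is large. Write $\delta(\varepsilon)=\sum d_q\varepsilon^q$. For any positive $\rho\in v(M^\times)$, a general $a$ of valuation $\rho$ satisfies
\[
v(\delta(a))=\min_q(v(d_q)+|q|\rho).
\]
Letting $\rho\to\infty$, we see that $d_q=0$ for $|q|<c_3$. Therefore $v(\tau(y(a)))\geq c_3v(a)$ for every $a$ with entries in $\frm_{\Omega^\flat}$, and this remains true after enlarging $\Omega$.

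Finally, choose $n$ such that the sum map sends $Y^n$ onto a translate of $A''$. Enlarge $\Omega$ so that we have $n$ independent copies of $K$ whose compositum satisfies (\ref{disj}). Let $y_1,\ldots,y_n$ be the corresponding copies of $y(\varepsilon)$. The map $(\varepsilon_i)\mapsto\sum y_i(\varepsilon_i)$ to $\hat{A}''$ is the completion of the sum map at a geometric generic point. It is flat, so its restriction to a suitable linear subspace is finite and flat. Hence there is $c_4>0$ such that any $y\in\hat{A}''(\frm_{\Omega^\flat})$ is of the form $\sum y_i(a_i)$ with $v(a_i)\geq c_4v(y)$. The lemma holds with $c=c_3c_4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lift}]
Any $\alpha\in\End(A_M)$ reduces to some $\bar\alpha\in\End(A')$, and $\alpha(P)=\tau(\bar\alpha x)$. For (1), by using a projector it is thus enough to show that $Z$ is a point if its stabilizer is finite. Let $y\in\hat{A}''(\frm_{\Omega^\flat})$. Lemma \ref{holder} gives $v(p^n\tau(y))\geq cp^nv(y)$. In characteristic zero, a non-torsion point $w$ of $\hat{A}$ satisfies $v(p^nw)=n+O(1)$. Hence $\tau(y)$ is a torsion point. On the other hand, $v(\tau(y))=v(y)$ if $v(y)<v(\varpi)$, and only finitely many torsion points have valuation at least $v(\varpi)/2$. This forces $A''=0$. Then $x\in\tilde{A}'(\kappa)$ and $P\in A(M)$.

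For (2), we first show that $Z$ lies in a translate of $A^\kappa$. The locus over $\overline{K'M}$ is defined over $\overline{M(\theta)}$ for some $\theta\in E^n(K')$, and each $\alpha(P,\theta)$ is a point of the same kind as $P$. By Lemma \ref{descent} (2), we may assume that $Z$ has finite stabilizer.

The restriction of $\tau$ to $\hat{A}''$ is given by series $\sum a_qy^q$ with $a_q\in\cO_M$ and exponents in $\bZ[1/p]_{\geq 0}$. By Lemma \ref{holder}, we have $a_q=0$ for $|q|<c$, as in its proof. Choose $b=p^{-e}$ with $b\dim A''\leq c$. Then the homomorphism $\tau$ kills the subgroup scheme $\{y_i^b=0\text{ for all }i\}$ of the perfection of $\hat{A}''$, base changed to $\cO_M$. This is the schematic kernel of the faithfully flat projection to the formal group with coordinates $y_i^b$. Hence the series lie in $\cO_M[[y^b]]$. Since $[p^e]$ factors through the $e$-th Frobenius, $p^e\tau$ is given by ordinary power series over $\cO_M$.

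It follows that $p^e\delta(\varepsilon)$ has coordinates in $(KM)[[\varepsilon]]$. The Taylor map sends orthonormal elements of $\cK$ to series which are linearly independent over $\Omega$: this is seen on their reductions, by applying (\ref{wronski}) to a $p$-power of them. Thus, by (\ref{move}), the locus of $p^e\delta(\varepsilon)$ over $\Omega$ is $p^eZ_\Omega-p^eP$. By Lemma \ref{descent} (1), the variety $p^eZ$ lies in a translate of $A^\kappa$, and so does $Z$.

Now take $h,h',n$ as in (\ref{trace}) for $A^\kappa$. Then $nP-hh'(P)\in A(M)$. Let $\bar{h}':A'\to T$ be the reduction of $h'$. Since $T$ is constant, we have $h'(P)=\tau(\bar{h}'x)=\bar{h}'(x_0)$. Thus $f=h\bar{h}'$ has the required property.
\end{proof}

\section{Lower ramification subgroups}\label{ram}

In this section, we pass to an ultraproduct and compare lower ramification subgroups of different depths. Fix $D$ and $r$. By the theory of Hilbert schemes and \cite[Theorem 6.14]{MFK}, there are an affine scheme $S$ of finite type over $\bZ$ and an abelian scheme $\cA\subseteq\bP^D_S$ such that every $A$ as in Theorem \ref{main} is the pull-back of $\cA$ by a point $s\in S(\cO_C)$. Replacing $S$ by the disjoint union of an open cover, we fix coordinates on $\hat{\cA}$.

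Consider a sequence of triples $(C,s,\Gamma)$, with $\Gamma$ of rank at most $r$. We omit its index, and assume that $g=\dim A_C$ is constant. For each term, let $L=C^\flat$ and $R=\cO_L$. Choose $t\in R$ with $R/t=\cO_C/p$ and a coefficient field $k\subseteq R$. Let $F$ be the $p$-th power map of $L$.

Fix a non-principal ultrafilter $\cU$ on $\mathbb{N}$. We denote ultraproducts along $\cU$ by a star, and their ultrapowers along $\cU$ by two stars. Thus $L^*\subseteq L^{**}$ are algebraically closed fields, with valuation rings $R^*\subseteq R^{**}$, coefficient fields $k^*\subseteq k^{**}$ and values in $\bR^*\subseteq\bR^{**}$. An element of $L^{**}$ is represented by a sequence in $L^*$. An ultraproduct of sets is called \emph{internal}. We use \L o\'s's theorem and \emph{saturation}: a countable family of internal sets with the finite intersection property has a common point. For $\rho,\sigma\geq 0$ in $\bR^{**}$, we write $\rho\ll\sigma$ if $n\rho<\sigma$ for all $n\in\mathbb{N}$, and $\rho\asymp\sigma$ if neither $\rho\ll\sigma$ nor $\sigma\ll\rho$ holds.

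For a prime ideal $\frp$ of $R^{**}$ and a subfield $L'\subseteq L^{**}$, we let $L'(\frp)$ denote the residue field of $L'\cap R^{**}_\frp$. It inherits a valuation from $v$. For $\sigma>0$, we have the prime ideals
\[
\frp_\sigma=\{x\mid v(x)\gg\sigma\}\subsetneq\frq_\sigma=\{x\mid nv(x)\geq\sigma\text{ for some }n\in\mathbb{N}\}.
\]
We let $\frp_0$ denote the maximal ideal. The standard part of $v/\sigma$ is a valuation of height one on $\Omega_\sigma=L^{**}(\frp_\sigma)$, with residue field $L^{**}(\frq_\sigma)$. Whenever we write $\Omega_\sigma$, we use this valuation. It is complete by saturation.

The \emph{class} of a non-zero $\sigma\in\bR^{**}$ is the image in $\bZ^{**}/\bZ^*$ of the element $m\in\bZ^{**}$ satisfying $p^m\leq|\sigma|<p^{m+1}$. For a class $\mu$ and $m\in\mu$, put
\[
L^\mu=F^m(L^*),\qquad k^\mu=F^m(k^*).
\]
These fields depend only on $\mu$, and the non-zero values of $L^\mu$ have class $\mu$. If $\sigma$ has class $\mu$, then $L^\mu(\frp_\sigma)$ is a complete, non-trivially valued subfield of $\Omega_\sigma$. For a set $\Sigma$ of classes, let $L_\Sigma\subseteq L^{**}$ be the algebraic closure of the compositum of $k^{**}$ and the $L^\mu$ with $\mu\in\Sigma$. We write $L_{\neq\mu}$ if $\Sigma$ is the complement of $\{\mu\}$, and $\cL$ if it is the set of all classes.

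\begin{lem}\label{indep}
Let $\frp$ be a prime ideal of $R^{**}$.
\begin{enumerate}
\item The class of any non-zero value of $L_\Sigma$ belongs to $\Sigma$.
\item $L_\Sigma(\frp)$ is algebraic over the compositum of $k^{**}$ and the $L^\mu(\frp)$ with $\mu\in\Sigma$.
\item $k^{**}$ and $L^\mu(\frp)$ are linearly disjoint over $k^\mu$. If $\Sigma\cap\Sigma'=\emptyset$, then the closures of $L_\Sigma(\frp)$ and $L_{\Sigma'}(\frp)$ in the completion of $L^{**}(\frp)$ are linearly disjoint over $k^{**}$.
\end{enumerate}
\end{lem}
\begin{proof}
In a valued field with a coefficient field, any finite-dimensional subspace over the coefficient field has a basis with distinct valuations. Moreover, in a sum of non-zero values of distinct classes, one term is infinitely larger in absolute value than the others. Hence any element of the ring generated by $k^{**}$ and the $L^\mu$ is a $k^{**}$-linear combination of monomials $\prod x_\mu$, with $x_\mu\in L^\mu$, having distinct valuations. This gives (1).

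Consider a quotient of two such combinations lying in $R^{**}_\frp$. After dividing both by the leading monomial of the denominator, all the monomials lie in $R^{**}_\frp$. If a monomial is a unit of this ring, then so is each of its factors. This gives (2). A basis with distinct valuations remains independent over $k^{**}$, which is the first assertion of (3). The second follows in the same way, since by (1) the two value groups intersect trivially.
\end{proof}

Next we approximate $A$ in characteristic $p$. The points $s$ define a point of $S(R^*/t)$. Embed $S$ in an affine space and lift the coordinates of this point to $R^*$. As $\frp$ decreases from $\frp_0$ to $\frq_1$, the locus of $s$ modulo $\frp$ over $k^*$ runs through a finite chain $S_0\subsetneq\cdots\subsetneq S_\ell$, in which $S_0$ is a point. For $j<\ell$, let $\Lambda_{j+1}\in\bR^*$ be the valuation at $s$ of a finite system of equations of $S_j$. Put $\Lambda_0=0$ and $\Lambda_{\ell+1}=1$. Then $\Lambda_j\ll\Lambda_{j+1}$, and the locus is $S_j$ exactly when $\frq_{\Lambda_{j+1}}\subseteq\frp\subseteq\frp_{\Lambda_j}$.

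The localization of $R^*$ at $\frq_{\Lambda_{j+1}}\cap R^*$ has a coefficient field containing $k^*$. Using it, we lift $s$ modulo $\frq_{\Lambda_{j+1}}$ to a point $s_j\in S_j(R^*)$. Let $A_j$ be the corresponding abelian scheme over $R^*$ and put $K_j=\overline{k^*(s_j)}\subseteq L^*$. We have the following.
\begin{itemize}
\item $A_0$ is the constant abelian scheme defined by the special fiber $\bar{A}$ of $A$.
\item $A_j$ and $A_{j+1}$ agree modulo an element of valuation $\asymp\Lambda_{j+1}$. Here $A_{\ell+1}$ means $A$.
\item The reduction of $s_j$ modulo $\frp_{\Lambda_j}$ is generic in $S_j$. Hence any $x\in K_j^\times$ satisfies $|v(x)|\leq n\Lambda_j$ for some $n\in\mathbb{N}$. The same holds for $\overline{k^{**}K_j}$, which has the same value group.
\end{itemize}
In particular, $\overline{k^{**}K_j}$ embeds in $L^{**}(\frp)$ for $\frp\subseteq\frp_{\Lambda_j}$. Thus any homomorphism over $L^{**}(\frp)$ between $A_j$ and itself, or between $A_j$ and an abelian variety defined over $k^{**}$, is defined over $\overline{k^{**}K_j}$ and lifts to $R^{**}$.

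Represent the $A_j$ by sequences. The following construction is made termwise. The above congruences identify $\tilde{A}(\cO_C)$ and all the $\tilde{A}_j(R)$ with
\[
\tilde{A}_0(R)=\tilde{A}_0(k)\times\hat{A}_0(\frm_L).
\]
Let $\pi$ and $\pi_j$ be the projections from this group onto $A(\cO_C)$ and $A_j(R)$. The second factor is a $\bQ_p$-vector space. Let $V$ be its subspace spanned by the second components of $\pi^{-1}(\Gamma)$ and of all the $\Ker(\pi_j)$. The kernels of $\pi$ and $\pi_j$ are Tate modules of rank at most $2g$. Their second components lie in a ball of radius less than one, and so depend $\bZ_p$-linearly on the element. Hence $\dim V\leq r+2g(\ell+2)$.

For an abelian variety $T$ over $k$, let $V(T)\subseteq\hat{T}(\frm_L)$ be the span of the images of $V$ under all homomorphisms over $k$ from the formal group of $\bar{A}$ to $\hat{T}$. It is functorial in $T$, and its dimension is bounded in terms of $\dim T$. Since the relative Frobenius is an isogeny, we have $F^mV(T)=V(T^{(m)})$, where $T^{(m)}$ is the twist of $T$ by $F^m$. Put
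\[
G=\tilde{A}_0(k)\times V(\bar{A}),\qquad \Gamma_j=\pi_j(G).
\]
Then $\Gamma\subseteq\pi(G)$, and $\Gamma_j$ is divisible and contains all torsion points of $A_j(R)$. A homomorphism acts on $\tilde{A}_0(R)$ through its special fiber. Hence $\Gamma_j$ is stable under $\End(A_j)$, and homomorphisms between $T_R$ and $A_j$ carry $T(k)\times V(T)$ and $\Gamma_j$ into each other.

Let $\hat\Gamma_j=\Gamma_j\cap\hat{A}_j(\frm_L)$. For $\rho>0$, its $\rho$-th lower ramification subgroup is
\[
\Gamma_{j,\rho}=\{P\in\hat\Gamma_j\mid v(P)\geq\rho\}.
\]
The $\bZ_p$-module $\hat\Gamma_j$ is a quotient of $T_p(\bar{A}(k))\times V(\bar{A})$. Thus its finitely generated submodules need a bounded number of generators. Since $v(pP)\geq pv(P)$, for any $E\geq 1$ there is a constant $c(E)$, independent of $\rho$ and of the term of the sequence, such that
\begin{equation}\label{index}
\#(\Gamma_{j,\rho}/\Gamma_{j,E\rho})\leq c(E).
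\end{equation}
The same holds for the lower ramification subgroups of $V(T)$ if $\dim T$ is bounded.

\begin{lem}\label{base}
Let $\sigma>0$ have class zero.
\begin{enumerate}
\item If $w\in\Gamma_j^{**}$ is congruent modulo $\frq_\sigma$ to a point of $A_j(R^*)$, then it is congruent modulo $\frp_\sigma$ to a point of $\Gamma_j^*$.
\item Let $T$ be an abelian variety over $k^*$. If $w\in V(T)^{**}$ vanishes modulo $\frq_\sigma$, then it is congruent modulo $\frp_\sigma$ to a point of $V(T)^*$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), after subtracting a suitable term of a sequence representing $w$, we may assume $w\equiv 0$ modulo $\frq_\sigma$. In both cases we may then assume $\sigma\in\bR^*$ and $v(w)\geq\sigma$. By (\ref{index}), the quotient of the $\sigma$-th subgroup by the $E\sigma$-th is finite, so it is equal to its ultrapower. Hence for any $E\in\mathbb{N}$ there is $w_E$ in $\Gamma_j^*$, or in $V(T)^*$, with $v(w-w_E)\geq E\sigma$. By saturation, the same group contains an element $w'$ with $v(w'-w_E)\geq E\sigma$ for all $E$.
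\end{proof}

We need an analogue of this lemma for the other classes. By the Dieudonn\'e-Manin classification, there is an isogeny of formal groups over $K_j$
\[
\psi:\hat{A}_j\to H=H_1\times\cdots\times H_e,
\]
where $H_l$ is defined over $\mathbb{F}_p$ and $[p^a]=F^{a_l}$ on $H_l$, for positive integers $a$ and $a_1<\cdots<a_e$. The series $\psi$ need not converge on any ball over $L$, and we use only its truncations. If $\sigma\gg\Lambda_j$, then $K_j$ is trivially valued in $\Omega_\sigma$, and $\psi$ does converge on $\hat{A}_j(\frm_{\Omega_\sigma})$.

\begin{prop}\label{depth}
Let $\sigma\gg\Lambda_j$ have class $\mu$, and let $w\in\hat\Gamma_j^{**}$ satisfy $v(w)\geq\sigma$. Then the point $\psi(w)\in H(\frm_{\Omega_\sigma})$ has coordinates in $L^\mu(\frp_\sigma)$.
\end{prop}
\begin{proof}
For $E\in\mathbb{N}$, let $R_E^*$ be the quotient of $R^*$ by the elements of valuation at least $E$, and $\psi_E$ be the truncation of $\psi$ in degree at most $2E^2$. The coefficients of $\psi_E$ have valuation at least $-n\Lambda_j$ for some $n$, and $\psi_E$ is additive up to terms of degree greater than $2E^2$. Also, a fixed power of each coordinate lies in the ideal generated by the components of $\psi$. Hence there are $E_0$ and, for each $E\geq E_0$, an integer $n_E$ with the following property. If $m\in\bZ^*$ and $p^m\geq n_E\Lambda_j$, then
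\[
\Gamma^*_{j,p^m/E}\to H(R_E^*),\quad x\mapsto F^{-m}\psi_E(x)
\]
is a homomorphism, and $v(x)/2\leq v(\psi_E(x))\leq E_0v(x)$ on its source. Let $\Delta(m,E)$ be the group of elements of its image of valuation at least one. It depends internally on $m$. By (\ref{index}), its order is bounded in terms of $E$.

The elements of $\Delta(m,E)$ come from $\Gamma^*_{j,p^m/E_0}$. This has two consequences, whenever the groups involved are defined.
\begin{enumerate}
\item[(a)] For $E'\geq E$, the reduction maps $\Delta(m,E')$ onto $\Delta(m,E)$.
\item[(b)] Let $b,c\in\mathbb{N}$ and $z\in\Delta(m,p^bE)$. If $F^{-b}[p^c]z$ has valuation at least one, then it belongs to $\Delta(m+b,E)$.
\end{enumerate}

In this proof, ``almost all $m$'' means all but finitely many $m\in\bZ^*$ with $p^m\geq\Lambda_j$. Let $\pr_l$ be the projection onto $H_l\subseteq H$. We claim that, for any $l$ and $E$ and for almost all $m$,
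\begin{equation}\label{stable}
\pr_l\Delta(m+a_l,E)=\pr_l\Delta(m,E)\subseteq\Delta(m,E).
\end{equation}
We use induction on $l$. Fix $n\geq 1$. For almost all $m$, by (a) and the induction hypothesis, any element of $\pr_l\Delta(m,E)$ comes from some $z\in\Delta(m,p^{na_l}E)$ whose components of index less than $l$ vanish. The operator $F^{-na_l}[p^{na}]$ is the identity on $H_l$, and it multiplies valuations on the later factors by at least $p^n$. By (b), we obtain an element of $\Delta(m+na_l,E)$ with the given $l$-th component, whose earlier components vanish and whose later components have valuation at least $p^n$.

The case $n=1$ gives $\pr_l\Delta(m,E)\subseteq\pr_l\Delta(m+a_l,E)$ for almost all $m$. The exceptions cut each progression of difference $a_l$ into finitely many intervals. By internal induction, the groups increase along each interval. Their orders are bounded, so they increase strictly only finitely many times. This proves the equality in (\ref{stable}), and shows that only finitely many groups $\pr_l\Delta(m,E)$ occur. Taking $p^n\geq E$, we then obtain
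\[
\pr_l\Delta(m+na_l,E)=\pr_l\Delta(m,E)\subseteq\Delta(m+na_l,E)
\]
for almost all $m$. This proves the claim.

In particular, the union of all the $\Delta(m,E)$ is a finite subset of $H(R_E^*)$. By \L o\'s's theorem, the same finite set contains $\Delta(m,E)$ for any $m\in\bZ^{**}$ with $p^m\gg\Lambda_j$. Choose $m$ with $p^m\asymp\sigma$ and $p^m\leq\sigma/2$. Then $F^{-m}\psi_E(w)\in\Delta(m,E)$. Thus $\psi_E(w)$ differs from a point with coordinates in $F^m(R^*)$ by terms of valuation at least $Ep^m$. Letting $E\to\infty$, we obtain the proposition from the completeness of $L^\mu(\frp_\sigma)$.
\end{proof}

\section{Limit points in characteristic $p$}

In this section, we determine the structure of the points of $\Gamma_j^{**}$. For an abelian variety $T$ over $k^\mu$ and $m\in\mu$, put
\[
V^\mu(T)=F^m(V(T^{(-m)})^*)\subseteq V(T)^{**}.
\]
This is independent of $m$ and functorial in $T$. A \emph{twisted point} of $A_j$ is a point $h(x)$, where $h:T\to A_j$ is a homomorphism over $R^{**}$ and one of the following holds:
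\begin{itemize}
\item $T$ is defined over $k^{**}$ and $x\in T(k^{**})$;
\item $T$ is defined over $k^\mu$ for some $\mu\neq 0$ and $x\in V^\mu(T)$.
\end{itemize}
Let $\cE_j\subseteq\Gamma_j^{**}$ be the group generated by $\Gamma_j^*$ and the twisted points. It is stable under $\End(A_j)$ and its points are rational over $\cL$.

Let $\frp\subseteq\frp_{\Lambda_j}$ be a prime ideal. The \emph{locus at $\frp$} of $P\in\Gamma_j^{**}$ is the locus over $\cL(\frp)$ of its reduction modulo $\frp$. We say that $P$ is \emph{regular at $\frp$} if there are $n>0$ and $y\in\cE_j$ such that the locus at $\frp$ of $nP-y$ is an abelian subvariety.

\begin{thm}\label{structure}
For $0\leq j\leq\ell$, every point of $\Gamma_j^{**}$ is regular at every non-zero prime ideal $\frp\subseteq\frp_{\Lambda_j}$.
\end{thm}

We verify regularity by the following criterion.

\begin{lem}\label{crit}
Let $\cW\subseteq\Gamma_j^{**}$ be stable under $\End(A_j)$. Suppose that any point of $\cW$ whose locus at $\frp$ has finite stabilizer has a multiple congruent modulo $\frp$ to a point of $\cE_j$. Then every point of $\cW$ is regular at $\frp$.
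\end{lem}
\begin{proof}
Let $P\in\cW$ and let $\alpha,\beta$ be projectors for the identity component $B$ of the stabilizer of its locus. By assumption, $n\alpha P\equiv y$ for some $n$ and $y\in\cE_j$. Then $n(\alpha+\beta)P-y\equiv n\beta P$ has locus $B$.
\end{proof}

Fix $j$, and call a point \emph{small} if it vanishes modulo $\frp_{\Lambda_j}$. For $\frp\subseteq\frp_{\Lambda_j}$, the reduction of $A_j(R^{**})$ modulo $\frp$ is bijective on torsion, so its kernel is a $\bQ$-vector space. For $\mu\neq 0$, choose $T_\mu,h_\mu,h'_\mu$ as in (\ref{trace}) for the subfield $k^\mu$. Let $\cE^\mu$ be the group of small points of $h_\mu(V^\mu(T_\mu))$, and $\cE^0$ be that of $\Gamma_j^*$. These are $\bQ$-vector spaces stable under $\End(A_j)$. Put $\cE^{\mathrm{s}}=\sum_\mu\cE^\mu\subseteq\cE_j$.

Since $h'_\mu h_\mu$ is a positive integer, we have $v(h_\mu x)\asymp v(x)$ for any non-zero formal point $x$ of $T_\mu$. Thus the valuation of a non-zero point of $h_\mu(V^\mu(T_\mu))$ has class $\mu$. Therefore, for $y^0\in\hat\Gamma_j^*$ and finitely many $y^\mu\in h_\mu(V^\mu(T_\mu))$,
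\begin{equation}\label{min}
v\Big(\sum_\mu y^\mu\Big)=\min_\mu v(y^\mu).
\end{equation}

\begin{lem}\label{succ}
Let $\sigma\gg\Lambda_j$ and let $w\in\Gamma_j^{**}$ vanish modulo $\frq_\sigma$. Then, modulo $\frp_\sigma$, a multiple of $w$ is rational over the closure of $\cL(\frp_\sigma)$. If the locus of $w$ at $\frp_\sigma$ has finite stabilizer, then $w$ is congruent modulo $\frp_\sigma$ to a point of $\cE^{\mathrm{s}}$.
\end{lem}
\begin{proof}
We may assume $v(w)\geq\sigma=p^m$ with $m\in\bZ^{**}$. Let $\mu$ be the class of $\sigma$. If $\mu=0$, the lemma follows from Lemma \ref{base} (1). Otherwise, put
\[
\Omega=\Omega_\sigma,\quad M=L^\mu(\frp_\sigma),\quad K=L_{\neq\mu}(\frp_\sigma),\quad \kappa=k^\mu.
\]
By Lemma \ref{indep}, the field $K$ is trivially valued in $\Omega$, the condition (\ref{disj}) holds and $\overline{KM}=\cL(\frp_\sigma)$. Choose $\phi:H\to\hat{A}_j$ over $K_j$ with $\phi\psi=p^c$. By Proposition \ref{depth}, we have $p^cw=\phi(u)$ in $A_j(\Omega)$ with $u\in H(\frm_M)$. This proves the first assertion.

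If the stabilizer is finite, Proposition \ref{formal} shows that $p^cw$ lies in the image of $h_\mu$ modulo $\frp_\sigma$. Hence a multiple of $w$ is congruent to $h_\mu(x)$, where $x=h'_\mu(p^cw)\in V(T_\mu)^{**}$. We have $v(F^{-m}x)\geq 1$. By Lemma \ref{base} (2) for $T_\mu^{(-m)}$, the point $x$ is congruent modulo $\frp_\sigma$ to a point of $V^\mu(T_\mu)$. Since $\cE^\mu$ is divisible, the lemma follows.
\end{proof}

\begin{lem}\label{limit}
Let $\frp\subsetneq\frp_{\Lambda_j}$ be a non-zero prime ideal which is not of the form $\frp_\sigma$. Let $w\in\Gamma_j^{**}$ be, modulo $\frp$, a limit of points of $\cE^{\mathrm{s}}$. If the locus $W$ of $w$ at $\frp$ has finite stabilizer, then $w$ is congruent modulo $\frp$ to a point of $\cE^{\mathrm{s}}$.
\end{lem}
\begin{proof}
Take a net in $\cE^{\mathrm{s}}$ converging to $w$ modulo $\frp$. By (\ref{min}), its $\mu$-components converge, uniformly in $\mu$, to points $w^\mu$ over the completion of $L^{**}(\frp)$.

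First we show that only finitely many $w^\mu$ are non-zero. The variety $W$ is defined over $L_{\Sigma_0}(\frp)$ for a finite set $\Sigma_0$ containing $0$. Suppose that $w^{\mu_l}\neq 0$ for distinct classes $\mu_1,\ldots,\mu_{g+1}$ outside $\Sigma_0$. We have $w^{\mu_l}=h_{\mu_l}(x_l)$, where $x_l$ is rational over the closure of $L_{\{\mu_l\}}(\frp)$. Since $x_l$ is a non-zero formal point, its locus $Z_l$ over $k^{**}$ has positive dimension. The point $w-\sum_l w^{\mu_l}$ is rational over the closure of $L_{\Sigma'}(\frp)$, where $\Sigma'$ consists of the remaining classes. Let $W_0$ be its locus over $L_{\Sigma_0}(\frp)$ and put $W_l=W_{l-1}+h_{\mu_l}(Z_l)$. By Lemma \ref{indep} (3), these $g+2$ points are independent, and so $W=W_{g+1}$. For some $l$ we have $\dim W_l=\dim W_{l-1}$. Then $W_l$, and hence $W$, is stable under $h_{\mu_l}(Z_l-Z_l)$. This is a contradiction.

Thus $w$ is a limit of points of $\sum_{\mu\in\Sigma}\cE^\mu$ for a finite set $\Sigma$. Let $I$ be the set of positive elements of $\bR^{**}$ which are less than $v(x)$ for all $x\in\frp$. By assumption, for any $\rho\in I$ there is $\rho'\in I$ with $\rho\ll\rho'$. If the elements of class $\mu$ are not cofinal in $I$, then the $\mu$-components of the net are eventually constant modulo $\frp$. We can then subtract them from $w$ and remove $\mu$ from $\Sigma$. Hence we may assume that $\Sigma$ is non-empty and that each of its classes is cofinal in $I$.

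For $\mu\neq 0$, choose $m_\mu\in\mu$ and put $U_\mu=V(T_\mu^{(-m_\mu)})^*$ and $\eta_\mu=h_\mu F^{m_\mu}$. Put $m_0=0$ and $U_0=\hat\Gamma_j^*$, and let $\eta_0$ be the inclusion. Put $U=\prod_{\mu\in\Sigma}U_\mu$ and $\eta=\sum_{\mu\in\Sigma}\eta_\mu$. Let $m$ be one of the $m_\mu$ with $\mu\in\Sigma$, and define
\[
J=\{\rho\in\bR^*\mid\rho p^m\in I\},\qquad U(\rho)=\{u\in U\mid v(w-\eta(u))\geq\rho p^m\}.
\]
The sets $U(\rho)$ with $\rho\in J$ are non-empty. It suffices to find a common point $u$: then $w\equiv\eta(u)$, and the components of $\eta(u)$ are small by (\ref{min}).

Given $\rho\in J$, choose $\rho_\mu\in\bR^*$ and $\rho'\in J$ with $\rho p^m\ll\rho_\mu p^{m_\mu}\ll\rho'p^m$, and take $u'\in U(\rho')$. By (\ref{min}), the internal set
\[
Y_\rho=\{u\in U\mid v(u_\mu-u'_\mu)\geq\rho_\mu\text{ for all }\mu\in\Sigma\}
\]
satisfies $U(\rho')\subseteq Y_\rho\subseteq U(\rho)$. If $J$ has a countable cofinal subset, saturation gives a common point.

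Suppose that it has none. Representing $w$, $\eta$ and $m$ by sequences indexed by $i\in\mathbb{N}$, we obtain internal sets $U_i(\rho)\subseteq U$, decreasing in $\rho$, such that $u\in U(\rho)$ if and only if $\{i\mid u\in U_i(\rho)\}\in\cU$. The intersection of those $U_i(\rho')$ which contain $u'$ lies in $U(\rho')$, hence in $Y_\rho$. By saturation, there is a finite set $\Phi_\rho\subseteq\mathbb{N}$ with
\[
\emptyset\neq\bigcap_{i\in\Phi_\rho}U_i(\rho')\subseteq U(\rho).
\]
There are only countably many finite subsets of $\mathbb{N}$, so one set $\Phi$ occurs for a cofinal set of $\rho$. Hence the internal set of $\rho$ with $\cap_{i\in\Phi}U_i(\rho)\neq\emptyset$ contains $J$. The set $J$ is bounded, since $\frp\neq 0$ and $\bR^*$ is cofinal in $\bR^{**}$ by saturation. It is also stable under doubling, so it has no supremum and is not internal. Thus $\cap_{i\in\Phi}U_i(\rho)$ is non-empty for some $\rho$ greater than every element of $J$. Any point of this intersection is the required common point.
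\end{proof}

\begin{lem}\label{prop}
If $P\in\Gamma_j^{**}$ is regular at $\frp_{\Lambda_j}$, then it is regular at every non-zero prime ideal $\frp\subseteq\frp_{\Lambda_j}$.
\end{lem}
\begin{proof}
Consider the prime ideals $\frq$ with $\frp\subseteq\frq\subseteq\frp_{\Lambda_j}$ and the points $P'=nP-y$, with $n>0$ and $y\in\cE_j$, whose locus at $\frq$ is an abelian subvariety $B$. Choose them so that $\dim B$ is maximal, and take projectors $\alpha,\beta$ for $B$. The point $w=\alpha P'$ vanishes modulo $\frq$. The point $\beta P'$ lies in $B$ and has locus $B$ at $\frq$, hence at every smaller prime ideal. If $w$ is congruent modulo $\frp$ to a point of $\cE^{\mathrm{s}}$, then $P$ is regular at $\frp$.

Suppose the contrary, and put
\[
\frp'=\{x\in R^{**}\mid v(x)\gg v(w-y')\text{ for all }y'\in\cE^{\mathrm{s}}\}.
\]
This is a prime ideal with $\frp\subseteq\frp'\subsetneq\frq$, and $w$ is not congruent modulo $\frp'$ to a point of $\cE^{\mathrm{s}}$. If $\frp'=\frp_\sigma$, let $\cW$ be the set of points of $\Gamma_j^{**}$ which are congruent modulo $\frq_\sigma$ to a point of $\cE^{\mathrm{s}}$. Otherwise, let $\cW$ be the set of those which are limits of points of $\cE^{\mathrm{s}}$ modulo $\frp'$. In both cases $w\in\cW$. By Lemmas \ref{crit}, \ref{succ} and \ref{limit}, some $n'w-y'$ with $y'\in\cE_j$ has as its locus at $\frp'$ an abelian subvariety $B'\subseteq\alpha(A_j)$. The latter two lemmas also show $B'\neq 0$.

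Moreover, in both cases $w$ modulo $\frp'$ is algebraic over the closure of $\cL(\frp')$. The residue field of this closure at $\frq$ is still $\cL(\frq)$. Hence $\beta P'$ modulo $\frp'$ is generic in $B$ over this closure, and in particular is independent of $w$. Thus the locus at $\frp'$ of
\[
n'(\alpha+\beta)P'-y'=n'\beta P'+(n'w-y')
\]
is $B+B'$. This contradicts the maximality of $\dim B$.
\end{proof}

It remains to pass from $A_j$ to $A_{j+1}$. Put
\begin{equation}\label{fields}
\sigma=\Lambda_{j+1},\quad\Omega=\Omega_\sigma,\quad M=L^*(\frp_\sigma),\quad\kappa=K_j,\quad K'=\overline{\kappa L_{\neq 0}(\frp_\sigma)}.
\end{equation}
By Lemma \ref{indep}, we have $\cL(\frp_\sigma)=\overline{K'M}$, and $K'$ is trivially valued in $\Omega$ and linearly disjoint from $k_M=L^*(\frq_\sigma)$ over $\kappa$. The twisted points of $A_j$ are rational over $K'$ modulo $\frp_\sigma$.

\begin{lem}\label{normal}
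Suppose that Theorem \ref{structure} holds for $j$. For any $x\in G^{**}$, there are $n>0$ and $c\in G^*$ such that
\[
\pi_j(nx-c)\equiv y+b\mod\frp_\sigma,
\]
where $y$ is a sum of twisted points and the locus of $b$ at $\frp_\sigma$ is an abelian subvariety $B$. Moreover, the subfield $K=\overline{K'(b)}$ of $\Omega$ is trivially valued and satisfies (\ref{disj}).
\end{lem}
\begin{proof}
Take $P'=n_1\pi_j(x)-y_1$ with $y_1\in\cE_j$ whose locus at $\frq_\sigma$ is an abelian subvariety $B$, and projectors $\alpha,\beta$ for $B$. By Lemma \ref{base} (1), the point $\alpha P'$ is congruent modulo $\frp_\sigma$ to a point of $\Gamma_j^*$. Multiplying $P'$ by $\alpha+\beta$ gives the required congruence with $b=\beta P'$. The point $b$ lies in $B$, and its reduction modulo $\frq_\sigma$ has transcendence degree $\dim B$ over $\cL(\frq_\sigma)$, which contains $K'$ and $k_M$. The remaining assertions follow from this.
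\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
We use induction on $j$. By Lemma \ref{prop}, only the regularity at $\frp_{\Lambda_j}$ has to be shown. For $j=0$, any point is congruent modulo $\frp_0$ to a point of $\bar{A}(k^{**})$, which is twisted.

Suppose that the theorem holds for some $j<\ell$, and use the notation of (\ref{fields}). We apply Lemma \ref{crit} to $\cW=\Gamma_{j+1}^{**}$. Let $P=\pi_{j+1}(x)$ be a point whose locus at $\frp_\sigma$ has finite stabilizer. Replacing $x$ by $nx-c$, we may assume $\pi_j(x)\equiv y+b$ as in Lemma \ref{normal}. The points $\pi_j(p^{-i}x)$ with $i\in\mathbb{N}$ then define an element of $\tilde{A}_j(K)$. The abelian scheme $A_{j+1}$ over $\cO_M$ lifts $A_j\otimes\cO_M/\varpi$ for some non-zero $\varpi\in\frm_M$, and $\pi_{j+1}(p^{-i}x)$ lifts $\pi_j(p^{-i}x)$. Hence $P$ modulo $\frp_\sigma$ is the image of this element under $\tau$.

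By Proposition \ref{lift} (2), we have $nP-f(y)-f(b)\in A_{j+1}(M)$ for a homomorphism $f:A_j\to A_{j+1}$ over $M$. The locus of $nP$ at $\frp_\sigma$ is a translate of $f(B)$, and so $f(B)=0$. For each twisted point $h(z)$ occurring in $y$, the homomorphism $fh:T\to A_{j+1}$ over $L^{**}(\frp_{\Lambda_{j+1}})$ lifts to $R^{**}$. Thus $f(y)$ is the reduction of some $y'\in\cE_{j+1}$. Now $nP-y'\in\Gamma_{j+1}^{**}$ reduces to a point of $A_{j+1}(M)$, which lifts to $A_{j+1}(L^*)=A_{j+1}(R^*)$ by Hensel's lemma. By Lemma \ref{base} (1), the point $nP-y'$ is congruent modulo $\frp_\sigma$ to a point of $\Gamma_{j+1}^*$. This verifies the hypothesis of Lemma \ref{crit} and completes the induction.
\end{proof}

\section{Application to the Tate-Voloch conjecture}

In this section, we return to characteristic zero and prove the theorems of the introduction. Let $\cO'\subseteq\cO''$ be the quotients of $\cO_C^*\subseteq\cO_C^{**}$ by the prime ideals $\{v\gg 1\}$, and $C'\subseteq C''$ be their fraction fields. These fields are algebraically closed, and complete for the standard part of $v$. The corresponding valuation rings $\cO_{C'}$ and $\cO_{C''}$ are localizations of $\cO'$ and $\cO''$. We have $\cO'/p^m=\cO_C^*/p^m$ and $\cO''/p^m=\cO_C^{**}/p^m$ for $m\in\mathbb{N}$.

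\begin{prop}\label{coset}
For any $P\in\Gamma^{**}$, the locus over $C'$ of its image in $A(C'')$ is a coset.
\end{prop}
\begin{proof}
Write $P=\pi(x)$ with $x\in G^{**}$. We apply Lemma \ref{normal} for $j=\ell$, so that $\sigma=1$. Replacing $x$ by $nx-c$ does not affect the assertion. Then the points $\pi_\ell(p^{-i}x)$ define an element of $\tilde{A}_\ell(K)$. With the notation of (\ref{fields}), we have $\cO_M/t=\cO_{C'}/p$ and $\cO_\Omega/t=\cO_{C''}/p$. Thus $\kappa\subseteq K$ and $C'\subseteq C''$ satisfy (\ref{disj}). The abelian scheme $A$ over $\cO_{C'}$ lifts $A_\ell\otimes\cO_{C'}/\varpi$ for some $\varpi\in\frm_{C'}$ dividing $p$, and $P$ is the image of the above element under $\tau$. Hence the assertion follows from Proposition \ref{lift} (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the theorem fails for $D$, $r$ and $m$. Then there is a sequence of quadruples $(C,A,X,\Gamma)$, with $\dim A_C$ constant, violating the conclusion for integers $N$ tending to infinity. For each term, let $\cP$ be the set of points of $\Gamma$ lying on $X$ modulo $p^N$. We apply the preceding constructions to this sequence. Finitely generated submodules of a free module over a valuation ring are free, so the number of forms defining $X$ can be bounded in terms of $D$. Thus we obtain a finitely presented subscheme $X$ over $\cO_C^*$. The sets $\cP^*$ and $\cP^{**}$ map to $X(C')$ and $X(C'')$, respectively.

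Call $(Q,\alpha)\in A(C')\times\End(A_{C'})$ admissible if $Q+\alpha(A_{C'})\subseteq X_{C'}$. Such a pair extends over the valuation ring $\cO'$, and by flatness the morphism $Q+\alpha$ factors through $X$ over $\cO'$. Say that it covers $P\in\cP^*$ if the reduction of $P$ belongs to $Q+\alpha(A(\cO'/p^m))$. Two pairs with the same $\alpha$ cover equal or disjoint sets.

We claim that finitely many admissible pairs cover $\cP^*$. Suppose the contrary, and enumerate the countable ring $\End(A_{C'})$ as $\alpha_1,\alpha_2,\ldots$. We can choose $P_i\in\cP^*$ inductively so that, for $i'<i$ and $l\leq i$, no admissible pair $(Q,\alpha_l)$ covers both $P_{i'}$ and $P_i$. Indeed, at each step only finitely many covered sets have to be avoided. The sequence $(P_i)$ defines $P\in\cP^{**}$. By Proposition \ref{coset}, its locus is $Q+\alpha_l(A_{C'})$ for some admissible pair. Hence $P=Q+\alpha_l(P')$ with $P'\in A(C'')=A(\cO'')$. Reducing modulo $p^m$, we see that $(Q,\alpha_l)$ covers $P_i$ for infinitely many $i$. This contradiction proves the claim.

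Reduce these finitely many pairs modulo $p^m$. By \L o\'s's theorem, they give pairs satisfying the conditions (1) and (2) of the theorem for infinitely many terms of the original sequence. This is a contradiction as soon as $N$ exceeds their number.
\end{proof}

The last two proofs use the vanishing of lower ramification subgroups beyond $1/(p-1)$: the reduction modulo $p^2$ is injective on the torsion of $A(\cO_C)$.

\begin{proof}[Proof of Theorem \ref{count}]
Apply Theorem \ref{main} to the torsion subgroup, with $m=2$. By assumption, each $\alpha_l$ vanishes on the special fiber, and hence $\alpha_l=0$. Thus any torsion point lying on $X$ modulo $p^N$ reduces to some $Q_l$, and at most one torsion point reduces to each $Q_l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TV}]
The abelian scheme $A$ is projective, since $\cO_C$ is normal. Suppose that, for each $i$, there is a torsion point $P_i\notin X(C)$ lying on $X$ modulo $p^i$. Apply Proposition \ref{coset} to the constant sequence given by $A$ and its torsion subgroup $\Gamma$, and to $P=(P_i)\in\Gamma^{**}$. The locus of $P$ is a coset $Q+B\subseteq X_{C'}$. The subvariety $B$ and a projector $\alpha$ for it are defined over $C$. Since $\alpha P=\alpha Q$ in $A(C'')$, the torsion points $\alpha P_i$ are congruent to each other modulo $p^2$ for $i$ in a set belonging to $\cU$. Hence they are equal, and so equal to $\alpha Q$. These $P_i$ lie in the finitely many components of $Q+\Ker(\alpha)$. One component contains $P_i$ for a set of $i$ belonging to $\cU$. It then contains $P$, and so it is $Q+B$. Thus $P_i\in X(C)$ for some $i$, which is a contradiction.
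\end{proof}

\end{document}
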